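# S-duality and generators for the chiral algebras of N=4 super Yang–Mills theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V(\mathfrak g)$ be the chiral algebra of four-dimensional $\mathcal N=4$ super Yang–Mills theory, defined by BRST reduction. For every gauge algebra $\mathfrak g$ we prove that $V(\mathfrak g)$ is generated by its superconformal algebra and the Casimir fields, and that it depends only on the Weyl group. In particular $V(\mathfrak{so}_{2n+1})\cong V(\mathfrak{sp}_{2n})$, as S-duality predicts. In types $A$, $B$, $C$ we also prove strong generation by the Casimir multiplets and the Beem–Rastelli Higgs branch conjecture.

## 1. Introduction

Let $\mathfrak g$ be a complex reductive Lie algebra of rank $r$, with adjoint group $G$, Cartan subalgebra $\mathfrak h$, root system $\Phi$ and Weyl group $W$. Beem, Lemos, Liendo, Peelaers, Rastelli and van Rees [B+] attach to $\mathcal N=4$ super Yang–Mills theory the vertex superalgebra
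$$V(\mathfrak g)=H^{\frac\infty2+\bullet}\big(\widehat{\mathfrak g},\mathfrak g;\beta\gamma(\mathfrak g)\big).$$
This is the relative BRST cohomology, in all ghost numbers, of a $\mathfrak g$-valued $\beta\gamma$-system $(X,Y)$ with ghosts $(b,c)$. There are three basic conjectures about it.

1. **Generators** [B+, Conjecture 3]. $V(\mathfrak g)$ is an $\mathcal N=4$ super $\mathcal W$-algebra generated by one multiplet for each Casimir invariant of $\mathfrak g$.
2. **S-duality.** Montonen–Olive duality predicts $V(\mathfrak g)\cong V({}^L\mathfrak g)$. More precisely, $V(\mathfrak g)$ should depend only on the reflection group $W$ [BMR].
3. **Higgs branch** [BR]. The associated variety of $V(\mathfrak g)$ is $(\mathfrak h\oplus\mathfrak h)/W$.

### Previous results

Costello and Gaiotto [CG] computed the cohomology in the large $N$ limit. Bonetti, Meneghelli and Rastelli [BMR] proposed free-field algebras attached to reflection groups. Arakawa, Kuwabara and Möller [AKM] used Hilbert schemes to construct, in type $A$, an algebra with the expected associated variety and supercharacter. The definitions in [BMR] and [AKM] differ from that of $V(\mathfrak g)$. Beem and Garner [BG] developed a Hodge theory for BRST complexes of this kind.

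The Higgs branch conjecture is known for genus zero class $\mathcal S$ [A] and for hypertoric theories [AFM]. Arakawa, Dai and Song [ADS] recently proved it for classical gauge groups with vector matter, and settled the conjecture of [B+] on the generators for superconformal QCD. Their reduction theorems assume a generically free action, which excludes the adjoint representation.

Strong generation for $SU(N)$ is the subject of a recent preprint of He [He]. We have not been able to compare our argument with that preprint, and we claim no priority for the $\mathfrak{sl}_N$ case of Theorems A and C.

### Results

Fix an invariant form $(\,,)$ on $\mathfrak g$ that is positive definite on $i\mathfrak k$, where $\mathfrak k$ is a compact real form compatible with $\mathfrak h$. Write
$$\mathcal O=\mathbb C[\mathfrak g]^G=\mathbb C[\mathfrak h]^W=\mathbb C[P_1,\dots,P_r],$$
with $P_i$ homogeneous of degree $p_i$. Put
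$$\mathsf f=\tfrac12(Y,Y),\qquad \mathsf s=(Y,b),\qquad \bar{\mathsf s}=(Y,\partial c),$$
and let $\mathsf F=\mathsf f_{(0)}$, $\mathsf S=\mathsf s_{(0)}$, $\bar{\mathsf S}=\bar{\mathsf s}_{(0)}$. The *multiplet* of a homogeneous $P\in\mathcal O$ of degree $p\ge1$ consists of the $4p$ fields
$$\mathsf F^j\,\mathsf S^{\epsilon}\,\bar{\mathsf S}^{\bar\epsilon}P(X),\qquad j\ge0,\quad \epsilon,\bar\epsilon\in\{0,1\},\quad j+\epsilon+\bar\epsilon\le p.$$
The multiplet of $\frac12(X,X)$ contains $\mathsf f,\mathsf s,\bar{\mathsf s}$ up to scalars. It generates the small $\mathcal N=4$ superconformal subalgebra of [B+].

**Theorem A.** For every $\mathfrak g$, the vertex superalgebra $V(\mathfrak g)$ is generated by $P_1(X),\dots,P_r(X)$ and $\mathsf f,\mathsf s,\bar{\mathsf s}$.

**Theorem B (S-duality).** Every isometry $\mathfrak h\to\tilde{\mathfrak h}$ that carries $W$ onto $\tilde W$ induces an isomorphism $V(\mathfrak g)\cong V(\tilde{\mathfrak g})$ matching the generators in Theorem A. In particular,
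$$V(\mathfrak{so}_{2n+1})\cong V(\mathfrak{sp}_{2n})\qquad\text{for all }n.$$

**Theorem C.** For $\mathfrak g=\mathfrak{sl}_N$, $\mathfrak{so}_{2n+1}$ or $\mathfrak{sp}_{2n}$, the multiplets of $P_1,\dots,P_r$ strongly generate $V(\mathfrak g)$.

**Theorem D.** For these same $\mathfrak g$, the associated variety of $V(\mathfrak g)$ is $(\mathfrak h\oplus\mathfrak h)/W$ as a Poisson variety. In particular $V(\mathfrak g)$ is quasi-lisse.

Subject to the remark on [He], these results are new to our knowledge. We do not prove finite strong generation or the Higgs branch conjecture in the remaining types, where extra strong generators are expected in general [BMR].

### Method

We start from the idea of Creutzig, Linshaw and Song [CLS, LS]. One filters a free-field algebra so that gauge invariance becomes invariance under $G[[t]]$ on an arc space. One then finds generators there and checks that they lift.

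Here invariants are replaced by cohomology, and we solve the arc-space problem only after inverting the discriminant. A variant of the Faithfulness Theorem of [ADS], proved below, shows that this suffices. Theorem A is a chiral analogue of the theorem of Levasseur and Stafford [LeS] on generators of $\mathcal D(\mathfrak h)^W$.

## 2. The BRST complex

Take components in an orthonormal basis of $i\mathfrak k$, with
$$Y^i(z)X^j(w)\sim\frac{\delta^{ij}}{z-w},\qquad b^i(z)c^j(w)\sim\frac{\delta^{ij}}{z-w}.$$
Let $\mathcal F=\mathcal F(\mathfrak g)$ be generated by $X,Y,b,\partial c$. The relative BRST complex is $\mathcal C=\mathcal F^G$. Its differential $Q$ is the zero mode of the usual BRST current, a combination of $(c,[X,Y])$ and $(b,[c,c])$. Put $V=V(\mathfrak g)=H(\mathcal C,Q)$.

Using creation operators, identify $\mathcal F$ with the polynomial superalgebra in the components of the *letters* $X_n,Y_n,b_n$ $(n\ge0)$ and $c_n$ $(n\ge1)$, where $\phi_n=\partial^n\phi/n!$. These are coordinates on the space of arcs $\phi(t)=\sum\phi_nt^n$ with $c(0)=0$. Products are computed by Wick's theorem. Restriction to $\mathfrak h$-valued arcs gives a map
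$$\rho:\mathcal C\to\mathcal F(\mathfrak h)^W,$$
which respects $\partial$ and the polynomial product.

**Gradings.** Give $X,Y,b,\partial c$ the degrees $\deg=0,1,1,1$ and $\deg'=1,0,1,1$, and let $\partial$ raise both by one. In either grading, $u_{(j)}$ shifts degree by the degree of $u$ minus $j+1$. Both gradings are nonnegative and are preserved by $Q$. Subscripts such as $V_0$ and $V_{\le1}$ refer to $\deg$.

The conformal weight is $(\deg+\deg')/2$. Its eigenspaces are finite-dimensional, and the weight zero space is $\mathbb C\mathbf 1$.

**The classical differential.** The *order* of a monomial is its number of letters $Y_n$ and $b_n$. Each contraction lowers order by one. Write $Q=Q_0+Q'$, where $Q_0$ is the part with exactly one contraction. Then $Q_0$ preserves order, while $Q'$ lowers both the order and the number of letters.

Up to signs that play no role, $Q_0$ is the derivation given on arcs by
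$$Q_0X=[c,X],\quad Q_0Y=[c,Y],\quad Q_0c=\tfrac12[c,c],\quad Q_0b=[X,Y]+[c,b].\tag{1}$$
This is the Chevalley–Eilenberg differential of $\mathfrak g\otimes\mathfrak m$, where $\mathfrak m$ is the augmentation ideal of $\Lambda=\mathbb C[t]\otimes\bigwedge(\theta_1,\theta_2)$. Clearly $\rho Q_0=0$.

**Basic cocycles.** For $g\in\mathcal O$ we write $g$ for $g(X)$. It has order zero and is killed by $Q_0$, so it is a cocycle. The elements $\mathsf f,\mathsf s,\bar{\mathsf s}$ are also killed by $Q_0$. Their images under $Q'$ are invariant and linear in one $[\mathfrak g,\mathfrak g]$-valued letter, hence zero. So they are cocycles too.

Their zero modes commute with $\partial$ and are derivations of both the vertex algebra and the polynomial algebra. They satisfy
$$\mathsf FX=Y,\qquad \mathsf SX=b,\quad \mathsf S\,\partial c=\partial Y,\qquad \bar{\mathsf S}X=\partial c,\quad \bar{\mathsf S}b=-\partial Y,$$
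and kill the other generators. Hence they supercommute. The conformal vector
$$T=\tfrac12(Y,\partial X)-\tfrac12(X,\partial Y)-(b,\partial c)=\big(\tfrac12\partial\mathsf F-\mathsf S\bar{\mathsf S}\big)\tfrac12(X,X)$$
is therefore a cocycle.

Let $\mathcal T$ be the $\mathcal O$-module of $G$-equivariant polynomial maps $\mathfrak g\to\mathfrak g$. It is free on the gradients $\nabla P_i$, and restriction identifies it with the module of $W$-equivariant maps $\mathfrak h\to\mathfrak h$ [Ko, So]. For $v\in\mathcal T$ and $\phi\in\{\partial X,Y,b,\partial c\}$, let $\phi[v]$ be the polynomial $(v(X),\phi)$. Then $\mathcal C_0=\mathcal O$, and $\mathcal C_1\cong\mathcal T^{\oplus4}$ is spanned by the $\phi[v]$.

**Lemma 2.1.** $\mathcal C_{\le1}$ lies in the vertex subalgebra generated by $\mathcal O,\mathsf f,\mathsf s,\bar{\mathsf s}$. Hence $V_{\le1}=\mathcal C_{\le1}$, and $\rho$ maps this space bijectively onto $\mathcal F(\mathfrak h)^W_{\le1}$.

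*Proof.* The four elements $\phi[\nabla P_i]$ are $\partial P_i$, $\mathsf FP_i$, $\mathsf SP_i$, $\bar{\mathsf S}P_i$. For $\phi\ne Y$ we have $g_{(-1)}\phi[v]=\phi[gv]$. For $\phi=Y$ the same holds up to a term $\partial X[w]$ with $w\in\mathcal T$. This proves the first assertion, so $Q$ vanishes on $\mathcal C_{\le 1}$. The last assertion follows from the descriptions of $\mathcal O$ and $\mathcal T$. ∎

Let $\varepsilon$ denote the coefficient of $\mathbf 1$ in the weight decomposition. The next lemma is the standard Poincaré duality argument.

**Lemma 2.2.** If $w\in V$ satisfies $\varepsilon(u_{(j)}w)=0$ for all $u\in V$ and $j\in\mathbb Z$, then $w=0$. In particular $V$ is simple.

*Proof.* On the weight $h$ subspace of $\mathcal F$, put
$$\langle u,w\rangle=\sum_{k\ge0}\frac1{k!}\,\varepsilon\big((L_1^ku)_{(2h-k-1)}w\big).$$
Up to phases depending on weight and parity, this is the invariant bilinear form of the free-field algebra $\mathcal F$. It is nondegenerate and $G$-invariant, so it is nondegenerate on $\mathcal C$.

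Now $Q$ is a derivation commuting with $L_1$, and $\varepsilon Q=0$. Thus $\langle Qu,w\rangle=\pm\langle u,Qw\rangle$, and the form descends to a nondegenerate form on $V$. This proves the first claim. Ideals are graded by conformal weight, so every nonzero ideal contains $\mathbf 1$. ∎

## 3. Arc-space cohomology away from the discriminant

Let $\delta\in\mathcal O$ restrict to $\prod_{\alpha>0}\alpha^2$ on $\mathfrak h$, and put $D=\delta_{(-1)}$.

**Proposition 3.1.** Restriction gives an isomorphism of supercommutative algebras
$$H(\mathcal C,Q_0)[\delta^{-1}]\cong\mathcal F(\mathfrak h)^W[\delta^{-1}].$$
This algebra is freely generated over $\mathcal O[\delta^{-1}]$ by the elements
$$\partial^n\big(\phi[\nabla P_i]\big),\qquad n\ge0,\quad 1\le i\le r,\quad \phi\in\{\partial X,Y,b,\partial c\}.\tag{2}$$

*Proof.* Filter by the number of letters other than $X_0$. This filtration is finite in each degree. By (1), the part of $Q_0$ preserving this number is the derivation $K$ with
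$$KX_n=\pm[c_n,X_0]\quad(n\ge1),\qquad Kb_n=\pm[X_0,Y_n]\quad(n\ge0),$$
which kills the other letters. The rest of $Q_0$ raises the number by one. It therefore suffices to show that $\rho$ is a quasi-isomorphism for $K$ after inverting $\delta$.

The set $\{\delta\ne0\}\subset\mathfrak g$ is $G\times_{N_G(\mathfrak h)}\mathfrak h^{\rm reg}$. Hence
$$\mathcal C[\delta^{-1}]=\big(\mathcal F(\mathfrak h)[\delta^{-1}]\otimes\mathcal F^\perp\big)^{N_G(\mathfrak h)},$$
where $\mathcal F^\perp$ is the polynomial superalgebra on the root components of the letters other than $X_0$.

The map $K$ is linear over the first factor. It sends the $\alpha$-components of $X_n$ and $b_n$ to those of $c_n$ and $Y_n$, multiplied by the unit $\pm\alpha(X_0)$. So the tensor product is a Koszul complex with cohomology $\mathcal F(\mathfrak h)[\delta^{-1}]$. Taking invariants of the reductive group $N_G(\mathfrak h)$ is exact, which gives the isomorphism.

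On $\mathfrak h$, the element (2) equals $(\nabla P_i(X_0),\partial^n\phi)$ plus a polynomial in letters of smaller degree. The vectors $\nabla P_i(x)$ form a basis of $\mathfrak h$ for regular $x$. So the elements (2) freely generate $\mathcal F(\mathfrak h)[\delta^{-1}]$ over $\mathbb C[\mathfrak h^{\rm reg}]$. They are $W$-invariant, and the last claim follows. ∎

Let $V^\circ\subset V$ be the span of all normally ordered monomials, with factors in any order, in the elements of $\mathcal O$ and the elements (2). It is stable under $D$.

**Proposition 3.2.** For every $v\in V$ there is a $k$ with $D^kv\in V^\circ$.

*Proof.* Represent $v$ by a cocycle $u$ of order at most $p$, and induct on $p$. The order $p$ part $u_p$ is $Q_0$-closed. By Proposition 3.1,
$$\delta^ku_p=\gamma+Q_0\beta$$
for some $k$, where $\gamma$ is a polynomial over $\mathcal O$ in the elements (2). We may take $\beta$ and $\gamma$ homogeneous of order $p$.

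Replace the products in $\gamma$ by normally ordered products. By Lemma 2.1 this gives a $Q$-cocycle $\hat\gamma$. The cocycle $D^ku-\hat\gamma-Q\beta$ has order less than $p$, so the induction hypothesis applies to it. ∎

## 4. Proof of Theorem A

The next lemma is a variant of the Faithfulness Theorem of [ADS]. The idea of combining two nonnegative gradings with a nonzero full contraction is theirs.

**Lemma 4.1.** Let $U\subset V$ be a bigraded vertex subalgebra containing $\delta(X)$ and $\delta(Y)$. Let $M$ be a $U$-module with a compatible grading by $\mathbb Z_{\ge0}^2$. If $D$ is locally nilpotent on $M$, then $M=0$.

*Proof.* We may assume that $\delta$ is not constant. Suppose $M\neq0$, and choose a bihomogeneous $v\ne0$ with $\deg v$ minimal. Then $\delta_{(j)}v=0$ for $j\ge0$. Choose $k$ with $D^kv=0$. The modes of $\delta$ commute, so for $n\geq k$
$$\delta(w)^nv\in w^{n-k+1}M[[w]].\tag{3}$$

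Put $x=\delta^n(X)$ and $y=\delta^n(Y)$, and let $L$ be the polynomial degree of $\delta^n$. By Wick's theorem,
$$y_{(j)}x=0\quad(j\ge L),\qquad y_{(L-1)}x=\kappa\mathbf 1,\quad\kappa\ne0.\tag{4}$$
Indeed, $\delta^n=\sum_I a_IX^I$ has real coefficients in our basis, and $\kappa=\sum_I I!\,a_I^2$.

Choose a bihomogeneous functional $v^*$ with $v^*(v)=1$. By locality,
$$(z-w)^L\,v^*\big(y(z)x(w)v\big)=(z-w)^L\,v^*\big(x(w)y(z)v\big).$$
This series is homogeneous of total degree zero in $z,w$, since $\deg x+\deg y=L$. By (3), the left side contains only powers $w^i$ with $i\ge n-k+1$. Since $\deg'y=0$ and $\deg'$ is nonnegative on $M$, the right side contains only powers $z^i$ with $i\ge-\deg'v$. So the series vanishes for large $n$.

The two matrix coefficients lie in the fields $\mathbb C((z))((w))$ and $\mathbb C((w))((z))$ respectively. Hence both vanish. But (4) gives
$$\operatorname{Res}_z(z-w)^{L-1}[y(z),x(w)]=\kappa\,\mathrm{id}_M,$$
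a contradiction. ∎

*Proof of Theorem A.* Let $U$ be the subalgebra generated by the stated elements. It contains $\delta(Y)$, which is obtained from $\delta(X)$ by applying a power of $\mathsf F$ and rescaling. It contains $V^\circ$ by Lemma 2.1. By Proposition 3.2, $D$ is locally nilpotent on the $U$-module $V/U$. Lemma 4.1 gives $V=U$. ∎

## 5. Proof of Theorem B

We first show that operator products in low degree depend only on $W$. We then show that these products determine $V$.

**Lemma 5.1.** Identify $V_{\le1}$ with $\mathcal F(\mathfrak h)^W_{\le1}$ by $\rho$. For homogeneous $u,u'\in V_{\le1}$, the following elements of $V_{\le1}$ depend only on $\mathfrak h$, its bilinear form, and $W$:
$$u_{(j)}u'\quad(j\ge0),\qquad u_{(j)}\mathsf f\quad(j\ge\deg u).$$

*Proof.* We apply $\rho$ to the Wick expansions. Consider first the terms with one contraction. By torus invariance, the derivative of an invariant polynomial in a root direction vanishes on $\mathfrak h$-valued arcs. So these terms restrict to the corresponding terms computed in $\mathcal F(\mathfrak h)$.

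There are never more than two contractions. Let $\mathrm dv_x$ denote the differential of $v$ at $x$, and let $\Delta$ be the Laplacian of $\mathfrak g$. In $u(z)u'$, two contractions occur only for $u=Y[v]$ and $u'=Y[w]$, and they give
$$-z^{-2}\operatorname{tr}_{\mathfrak g}\big(\mathrm dv_{X(z)}\,\mathrm dw_{X(0)}\big).$$
In $u(z)\mathsf f$, two contractions give $\frac12z^{-2}e^{z\partial}\Delta g$ for $u=g$, and $\frac12z^{-2}e^{z\partial}\phi[\Delta v]$ for $u=\phi[v]$. If $\phi=\partial X$, there is also a universal multiple of $z^{-3}e^{z\partial}\operatorname{div}v$.

For $x\in\mathfrak h$, the map $\mathrm dv_x$ preserves $\mathfrak h$. Equivariance gives $\mathrm dv_x([e,x])=[e,v(x)]$ for $e\in\mathfrak g$. So $\mathrm dv_x$ acts on $\mathfrak g_\alpha$ by the polynomial $\alpha(v(x))/\alpha(x)$. For $x,x'\in\mathfrak h$ we get
$$\operatorname{div}v(x)=\operatorname{tr}_{\mathfrak h}\mathrm dv_x+\sum_{\alpha\in\Phi}\frac{\alpha(v(x))}{\alpha(x)},$$
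$$\operatorname{tr}_{\mathfrak g}(\mathrm dv_x\,\mathrm dw_{x'})=\operatorname{tr}_{\mathfrak h}(\mathrm dv_x\,\mathrm dw_{x'})+\sum_{\alpha\in\Phi}\frac{\alpha(v(x))\,\alpha(w(x'))}{\alpha(x)\,\alpha(x')}.$$
Each summand is unchanged when $\alpha$ is rescaled, and each reflecting hyperplane accounts for exactly two roots. So both expressions depend only on $W$.

The same then holds for $\Delta g=\operatorname{div}\nabla g$. It holds for $\Delta v$ because
$$\Delta(g\nabla P)=(\Delta g)\nabla P+2\,\mathrm d(\nabla P)(\nabla g)+g\nabla\Delta P.\qquad∎$$

For the next lemma, let $\mathbb V$ be any $\mathbb Z_{\ge0}$-graded vertex superalgebra with an even element $\delta\in\mathbb V_0$, and let $D=\delta_{(-1)}$. The modes of $\delta$ commute. Call a graded subspace $N$ *stable* if all these modes preserve it. Its saturation
$$\operatorname{Sat}N=\{v\in\mathbb V:D^kv\in N\text{ for some }k\}$$
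is again stable, and $D$ is injective on $\mathbb V/\operatorname{Sat}N$.

**Lemma 5.2.**

(a) Let $N$ be stable and $u\in\mathbb V$. If all modes of some $D^ku$ map $N$ into $\operatorname{Sat}N$, then so do all modes of $u$.

(b) If $U$ is a graded vertex subalgebra containing $\delta$, then so is $\operatorname{Sat}U$.

*Proof.* (a) It suffices to treat $k=1$. Write $\delta(z)=\delta_+(z)+\delta_-(z)$, where $\delta_+(z)=D+O(z)$ is the regular part. For $v\in N$,
$$(Du)(z)v=\delta_+(z)u(z)v+u(z)\delta_-(z)v.$$
The coefficients of $\delta_-(z)v$ lie in $N$ and have smaller degree than $v$. By induction on $\deg v$, we get $\delta_+(z)u(z)v=0$ in $(\mathbb V/\operatorname{Sat}N)((z))$. The constant term $D$ of $\delta_+(z)$ is injective on this quotient, so $u(z)v=0$ there.

(b) By (a), modes of elements of $\operatorname{Sat}U$ map $U$ into $\operatorname{Sat}U$. In particular $\partial$ preserves $\operatorname{Sat}U$. By skew-symmetry, modes of elements of $U$ then preserve $\operatorname{Sat}U$. Now apply (a) with $N=\operatorname{Sat}U$. ∎

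*Proof of Theorem B.* Identify $(\mathfrak h,W)$ with $(\tilde{\mathfrak h},\tilde W)$. The two discriminants are proportional, and we rescale one so that they agree. Work in the product vertex algebra $\mathbb V=V\times\tilde V$, with the element $(\delta,\delta)$.

Let $\mathcal B\subset\mathbb V$ be the graph of the identification $V_{\le1}\cong\tilde V_{\le1}$, and put $\mathbf f=(\mathsf f,\tilde{\mathsf f})$. Let $\mathcal U$ be the subalgebra generated by $\mathcal B$. Its two projections contain $V^\circ$ and $\tilde V^\circ$. We show that $\operatorname{Sat}\mathcal U$ is the graph of an isomorphism.

*Step 1. The $\mathcal U$-submodule $\mathcal M$ generated by $\mathbf 1$ and $\mathbf f$ has $\mathcal M_0=\mathcal B_0$.*

By Lemma 5.1, $\mathcal B$ is closed under nonnegative products. So the modes of its elements span a graded Lie superalgebra of operators. By the same lemma, the modes that lower degree map $\mathcal B+\mathbb C\mathbf f$ into $\mathcal B$. The modes that preserve degree are the $g_{(-1)}$ with $g\in\mathcal B_0$ and the $u_{(0)}$ with $u\in\mathcal B_1$. These preserve $\mathcal B_0$.

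By the PBW theorem, $\mathcal M$ is spanned by vectors obtained from $\mathbf 1$ or $\mathbf f$ by applying first lowering modes, then preserving modes, then raising modes. A nonzero such vector of degree zero involves no raising mode, so it lies in $\mathcal B_0$.

*Step 2. $\mathbf f\in\operatorname{Sat}\mathcal U$.*

By Proposition 3.2, for some $k$ there is an element $(D^k\mathsf f,\tilde u)\in\mathcal U_2$. Put $w=D^k\tilde{\mathsf f}-\tilde u$, so that $(0,w)\in\mathcal M$. We must show $w=0$.

The $\mathcal U$-submodule generated by $(0,w)$ has the form $0\times N$. By Step 1, $N_0=0$. Since $\tilde V_0=\mathcal O$ is a domain, $(\operatorname{Sat}N)_0=0$ too.

Let $u\in\tilde V$. By Proposition 3.2, some $D^lu$ lies in $\tilde V^\circ$, so its modes preserve $N$. By Lemma 5.2(a), $u_{(j)}w\in\operatorname{Sat}N$ for all $j$. Hence $\varepsilon(u_{(j)}w)=0$, and Lemma 2.2 gives $w=0$.

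*Step 3.* By Lemma 5.2(b), $\mathcal G=\operatorname{Sat}\mathcal U$ is a vertex subalgebra. It contains $\mathcal B$ and $\mathbf f$. It also contains the pairs corresponding to $\mathsf s=\mathsf F(X,b)$ and $\bar{\mathsf s}=\mathsf F(X,\partial c)$. By Theorem A it surjects onto both $V$ and $\tilde V$.

The kernel of either projection is therefore an ideal of the other factor. By Step 1, $\mathcal G_0$ is the diagonal copy of $\mathcal O$, so neither ideal contains the vacuum. Both factors are simple, so both kernels vanish. Thus $\mathcal G$ is the graph of the required isomorphism. ∎

The isomorphism preserves $T$, both gradings and the ghost number, because it matches the generators.

## 6. Proof of Theorem C

Let $R_V=V/V_{(-2)}V$ be Zhu's $C_2$-algebra. Homogeneous elements strongly generate $V$ if and only if their images generate $R_V$ [Li]. We first take $\mathfrak g=\mathfrak{gl}_N$, or $\mathfrak g=\mathfrak{sp}_N$ with $N$ even, with the trace form.

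**The large $N$ complex.** For $\mathfrak{gl}$, let $\mathcal N$ be the span of formal traces of nonempty words in the letters, modulo graded cyclicity. For $\mathfrak{sp}$, impose also the signed reversal relation given by the symplectic transpose. By the fundamental theorems for matrix invariants [Pr], the evaluation map $\operatorname{Sym}\mathcal N\to\mathcal C$ is bijective in any bounded range of weights once $N$ is large.

Wick's theorem expresses $Q$ and all $j$-th products of multitraces as sums of multitraces. These formulas hold for every $N$, and their coefficients are polynomials in $N$. Substituting any number $\nu$ for $N$ defines operations on $\operatorname{Sym}\mathcal N$.

These operations make $\operatorname{Sym}\mathcal N$ a differential vertex superalgebra $\mathcal C^\nu$. Indeed, each instance of an axiom is a polynomial identity in $\nu$ that holds for infinitely many values. For the same reason, all members of the multiplets of the $\operatorname{tr}X^p$ are cocycles in $\mathcal C^\nu$. For each $N$, evaluation is a homomorphism $\mathcal C^N\to\mathcal C$.

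The following large $N$ computation is known [CG]. We include the argument.

**Lemma 6.1.** For every $\nu$, the multiplets of $\operatorname{tr}X^p$, $p\ge1$, strongly generate $H(\mathcal C^\nu,Q)$.

*Proof.* By (1), $Q_0$ preserves $\mathcal N$, so $H(\mathcal C^\nu,Q_0)=\operatorname{Sym}H(\mathcal N,Q_0)$. It suffices to show that the multiplets and their derivatives span $H(\mathcal N,Q_0)$. The induction in Proposition 3.2, with $\delta$ replaced by $1$, then proves the lemma.

For $\mathfrak{gl}$, the complex $\mathcal N$ is the graded dual of Connes' cyclic complex of $\mathfrak m$. The reduced cyclic homology of the free supercommutative algebra $\Lambda$ is $\overline{HC}_{p-1}(\Lambda)\cong d\Omega_\Lambda^{p-1}$ [Lo, §§3.2, 5.4], where $p$ is the word length.

Let $s$ count form degree, $q$ the degree in $t$, and $x$ the degree in $\theta_1,\theta_2$. By the Poincaré lemma, the Hilbert series of $H(\mathcal N,Q_0)$ is
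$$\frac{s}{1+s}\left(\frac{(1+sq)(1+x)^2}{(1-q)(1-sx)^2}-1\right)=\frac1{1-q}\left(\frac{(1+sq)(1+sx^2)}{(1-sx)^2}-1\right).$$
The cocycle $\partial^k\mathsf F^j\mathsf S^\epsilon\bar{\mathsf S}^{\bar\epsilon}\operatorname{tr}X^p$ contributes $s^px^{p+\epsilon-\bar\epsilon}q^{k+\bar\epsilon}$. Summing over $k\ge0$, $p\geq1$ and $j+\epsilon+\bar\epsilon\le p$ gives exactly the right side.

It remains to check linear independence in cohomology. Evaluate at $N=1$, where $Q_0=0$. The part of this cocycle with the most fermions is a nonzero multiple of
$$\partial^k\big(X^{p-j-\epsilon-\bar\epsilon}\,Y^j\,b^\epsilon(\partial c)^{\bar\epsilon}\big),$$
and these polynomials are linearly independent.

For $\mathfrak{sp}$, the complex $\mathcal N$ is the space of coinvariants of an involution of the $\mathfrak{gl}$ complex. Its cohomology is therefore spanned by the images of the same classes. ∎

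*Proof of Theorem C.* The image of $H(\mathcal C^N,Q)\to V$ is a vertex subalgebra containing the generators in Theorem A. So the map is onto. By Lemma 6.1, the multiplets of all the $\operatorname{tr}X^p$ generate $R_V$.

Let $R'\subset R_V$ be the subring generated by the multiplets of $P_1,\dots,P_r$. If $j+\epsilon+\bar\epsilon>p_i$, then $\mathsf F^j\mathsf S^\epsilon\bar{\mathsf S}^{\bar\epsilon}P_i$ is zero or a multiple of $\partial(P_i(Y))$. In either case it vanishes in $R_V$. So $R'$ is stable under the derivations $\mathsf F,\mathsf S,\bar{\mathsf S}$. It contains every $\operatorname{tr}X^p$, and hence $R'=R_V$.

This proves the theorem for $\mathfrak{gl}_N$ and $\mathfrak{sp}_{2n}$, with any choice of the $P_i$. For $\mathfrak{sl}_N$, use $V(\mathfrak{gl}_N)=V(\mathfrak{sl}_N)\otimes\mathcal F(\mathfrak{gl}_1)$. Take as basic invariants $\operatorname{tr}X$ and those of $\mathfrak{sl}_N$, and set the $\mathfrak{gl}_1$ generators to zero in the $C_2$-algebra. The case $\mathfrak{so}_{2n+1}$ follows from Theorem B. ∎

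## 7. Proof of Theorem D

The associated variety is the spectrum of $R_V$ modulo its nilradical. Define $\pi:\mathcal C\to\mathbb C[\mathfrak h\oplus\mathfrak h]^W$ by applying $\rho$ and setting all letters other than $X_0,Y_0$ to zero.

We have $\pi Q_0=0$. A monomial with $k$ letters has weight at least $k/2$, with equality exactly when it involves only $X_0,Y_0$. Since $Q'$ preserves weight and lowers the number of letters, $\pi Q'=0$ as well. So $\pi$ induces a ring homomorphism
$$\pi:R_V\to\mathbb C[\mathfrak h\oplus\mathfrak h]^W.$$
It is Poisson, by the one-contraction argument in Lemma 5.1. Its image contains all polarizations $\pi(\mathsf F^jg)$ of invariants $g\in\mathcal O$. In types $A$, $B$, $C$ these generate the target, by Weyl's theorem on multisymmetric functions.

Theorem D therefore follows from Theorem C and the next proposition, which holds in every type.

**Proposition 7.1.** If $R_V$ is finitely generated, then $\ker\pi$ is its nilradical.

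*Proof.* By Proposition 3.2, $R_V[\delta^{-1}]$ is generated over $\mathcal O[\delta^{-1}]$ by the $Y[\nabla P_i]$ and by odd elements. The images $\pi(Y[\nabla P_i])$ are algebraically independent over $\mathcal O$. So every element of $\ker\pi$ becomes nilpotent after multiplication by a power of $\delta$. It suffices to show that no minimal prime of $R_V$ contains $\delta$.

Suppose that a minimal prime $\mathfrak p$ contains $\delta$. Recall that in characteristic zero, even derivations preserve minimal primes and the nilradical. We will show that, near $\mathfrak p$, high powers of $\delta$ lie too deep in Li's filtration for (4) to hold. The comparison of charge with filtration degree is in the spirit of [DM].

*Step 1. There are an even $\xi\in V$ with image in $\mathfrak p$, and $u\in\mathcal O\setminus\mathfrak p$, such that*
$$\xi_{(0)}\delta^n=n\,u_{(-1)}\delta^n\qquad\text{for all }n.\tag{5}$$

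Let $Z\subset\mathfrak h$ be the zero set of $\mathfrak p\cap\mathcal O$. It is nonempty and lies in the union of the root hyperplanes. Call an intersection of root hyperplanes a *flat*. Choose $x\in Z$ so that the smallest flat $E$ through $x$ has the largest possible dimension, say $e$. Then $Z$ lies in the union of the flats of dimension at most $e$, and $E$ is the only one of them containing $x$.

Let $q_E$ be half the squared length of the projection to $E^\perp$. Choose a polynomial $\varphi$ with $\varphi(x)=1$ that vanishes on the other flats of dimension at most $e$ and on $Wx\setminus\{x\}$. Let $W_x$ be the stabilizer of $x$, and put
$$g=\frac1{|W_x|}\sum_{w\in W}w\big(q_E\,\varphi^3\big)\in\mathcal O.$$
Then $g$ vanishes on $Z$, so $g\in\mathfrak p$. Also $g-q_E$ vanishes to third order at $x$.

Put $\xi=\mathsf Fg=Y[\nabla g]$. Its image lies in $\mathfrak p$, since $\mathsf F$ is an even derivation. On $\mathcal O$, the operator $\xi_{(0)}$ is differentiation along $\nabla g$. So (5) holds with
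$$u=\sum_{\alpha\in\Phi}\frac{\alpha(\nabla g)}{\alpha}\in\mathcal O.$$
At $x$, the summand equals $1$ if $\alpha(x)=0$ and equals $0$ otherwise. Hence $u(x)\ne0$, and $u\notin\mathfrak p$.

*Step 2. An injectivity statement.*

Let $F^\bullet V$ be Li's decreasing filtration, with $F^iV=V$ for $i\le0$. We use these facts from [Li]:

- For $v\in F^lV$, the mode $v_{(j)}$ maps $F^iV$ into $F^{i+l-j-1}V$, and into $F^{i+l-j}V$ if $j\ge0$.
- $B=\bigoplus_iB^i=\operatorname{gr}^FV$ is a supercommutative differential algebra, generated as such by $B^0=R_V$.

The operator $\xi_{(0)}$ induces a derivation $\vartheta$ of $B$ that preserves each $B^i$ and commutes with $\partial$. Let $m$ be the polynomial degree of $\delta$.

We claim that there are $n\ge1$ and an even $a\in R_V\setminus\mathfrak p$ such that
$$\vartheta-nu\ \text{ is injective on }B^i[a^{-1}]\text{ for all }i\le nm.\tag{6}$$

Let $y_1,\dots,y_s$ be parity-homogeneous generators of $\mathfrak p$. First choose $a$ so that they are nilpotent in $R_V[a^{-1}]$. Let $I\subset B[a^{-1}]$ be the ideal generated by all the $\partial^jy_l$. Each of these generators is nilpotent.

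We have $\vartheta(R_V)\subset\mathfrak p$. For even $y$ this holds because $\vartheta y=-\{y,\xi\}$ and the derivation $\{y,\cdot\}$ preserves $\mathfrak p$. For odd $y$ it holds because $\mathfrak p$ contains all odd elements. Hence $\vartheta$ maps $B[a^{-1}]$ into $I$, and acts $B[a^{-1}]$-linearly on each $I^k/I^{k+1}$.

Write $\vartheta y_l=\sum_{l'} \mu_{ll'}y_{l'}$, and regard $\mu$ as a matrix over the domain $R_V/\mathfrak p$. Let $\chi_k$ be the characteristic polynomial of $\mu$ acting as a derivation on the $k$-th tensor power. Its roots are the sums of $k$ eigenvalues of $\mu$.

Filter $I^k/I^{k+1}$ by the total number of derivatives in its generators $\partial^{j_1}y_{l_1}\cdots\partial^{j_k}y_{l_k}$. Modulo terms with fewer such derivatives, $\vartheta$ acts on each factor through $\mu$. By Cayley–Hamilton, $\chi_k(\vartheta)$ is locally nilpotent on $I^k/I^{k+1}$. Thus $\vartheta-nu$ is injective there whenever $\chi_k(nu)$ is a unit.

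On an algebraic closure of $\operatorname{Frac}(R_V/\mathfrak p)$, choose a $\mathbb Q$-linear functional $\ell$ with $\ell(u)=1$. Let $\lambda$ be a positive integer bounding $|\ell|$ on the eigenvalues of $\mu$. Then $\chi_k(nu)\ne0$ whenever $k\lambda<n$.

Put $J=2\lambda m$. By nilpotence there is an $M$ such that any product of more than $M$ factors $\partial^jy_l$ with $j<J$ vanishes. A nonzero product of $k$ generators of $I$ therefore lies in some $B^i[a^{-1}]$ with $i\ge J(k-M)$.

Take $n=2\lambda M+1$. If $I^k\cap B^i[a^{-1}]\ne0$ for some $i\le nm$, then
$$k\lambda\le\lambda M+n/2<n.$$
Now multiply $a$ by even lifts of the finitely many nonzero elements $\chi_k(nu)$ with $k\lambda<n$. For $i\le nm$, the $I$-adic filtration of $B^i[a^{-1}]$ is finite, and $\vartheta-nu$ is injective on each of its quotients. This proves (6).

*Step 3. The contradiction.*

Lift $a$ to an even element of $V$, and put $A=a_{(-1)}$ and $L=nm$. We have
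$$[A,v_{(j)}]=\sum_{i\ge0}(-1)^i(a_{(i)}v)_{(j-1-i)}.$$
By induction, for any $v\in V$,
$$(\operatorname{ad}A)^i(v_{(j)})\ \text{ maps }F^lV\text{ into }F^{l+i-j-1}V.\tag{7}$$

Consider the algebra of operators on $V/F^{L+1}V$ generated by all $v_{(-1)}$ and $v_{(0)}$. By (7), $\operatorname{ad}A$ is locally nilpotent on it. So the powers of $A$ form an Ore set, and localization at $A$ is exact.

The localized module $(V/F^{L+1}V)[A^{-1}]$ has a finite filtration with quotients $B^i[a^{-1}]$, $i\le L$. On these quotients $\xi_{(0)}-nu_{(-1)}$ acts as $\vartheta-nu$. By (6) it is injective on the localized module, and by (5) it kills $\delta^n$. Hence
$$A^k\delta^n\in F^{L+1}V\qquad\text{for some }k.$$

Let $y=\delta^n(Y)$. By (4),
$$\kappa\,A^{k+L}\mathbf 1=A^{k+L}y_{(L-1)}\delta^n=\sum_i\binom{k+L}{i}\,(\operatorname{ad}A)^i(y_{(L-1)})\,A^{k+L-i}\delta^n.$$
By (7), the terms with $i>L$ lie in $F^1V$. So do the terms with $i\le L$, since then $A^{k+L-i}\delta^n\in F^{L+1}V$. Thus $a^{k+L}=0$ in $R_V=V/F^1V$, which contradicts $a\notin\mathfrak p$. ∎

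Finally, $(\mathfrak h\oplus\mathfrak h)/W$ has finitely many symplectic leaves. So $V(\mathfrak g)$ is quasi-lisse in types $A$, $B$, $C$, and Theorem D is proved.
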